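\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\epsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\lf}{lf}

\title{Fast Mixing in Spin Glasses up to the Dynamical Transition}
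\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Glauber dynamics for the zero-field Ising mixed $p$-spin model at every inverse temperature below the dynamical threshold $\beta_d$ predicted in statistical physics. We prove that, up to exponentially small error terms, the Gibbs measure satisfies a dimension-free Poincar\'e inequality and approximate tensorization of entropy with constant $O(\log n)$. Consequently, Glauber dynamics at a fixed temperature mixes in $O(n\log^2 n)$ updates from every $e^{cn}$-warm start, and from every configuration outside a set of exponentially small Gibbs mass.

The main idea is to apply a log-Sobolev inequality in the disorder to the heat kernel of the chain. As applications, we obtain a dimension-free covariance bound and a sampler that runs in nearly linear time in the input size and uses a bounded number of temperatures.
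\end{abstract}

\section{Introduction}

Our subject is the mixed $p$-spin model on $\{\pm1\}^n$. Fix a nonzero polynomial $\xi(q)=\sum_{p=2}^{p_*}\xi_pq^p$ with nonnegative coefficients and an inverse temperature $\beta$. The Gibbs measure is
\[
\mu(\sigma)=\frac{e^{H(\sigma)}}{Z},\qquad H(\sigma)=\sum_{I\subset[n],\ 2\le|I|\le p_*}a_IJ_I\sigma_I,\qquad a_I=\beta\sqrt{\frac{\xi_{|I|}\,|I|!}{n^{|I|-1}}},
\]
where $\sigma_I=\prod_{i\in I}\sigma_i$ and the \emph{disorder} $J=(J_I)$ is standard Gaussian. In \emph{Glauber dynamics}, each site has a rate-one Poisson clock. When the clock rings, the spin is resampled from its conditional law under $\mu$. We write $P_t$ for the semigroup, so time $t$ corresponds to about $nt$ updates.

Adhikari, Brennecke, Xu and Yau \cite{ABXY} proved a dimension-free spectral gap for this chain at sufficiently high temperature. Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV} strengthened this to approximate tensorization of entropy and optimal mixing. For the pure model $\xi(q)=q^p$, both results need $\beta\lesssim(p^3\log p)^{-1/2}$.

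\paragraph{The dynamical transition.} Physicists predict that the dynamics relaxes quickly in a much larger range \cite{KT,FLPR}, namely for all $\beta$ below
\[
\beta_d=\inf\{\beta>0:\ q=\psi(\beta^2\xi'(q))\text{ for some }q\in(0,1]\},\qquad \psi(s)=\E_{h\sim N(s,s)}\tanh^2h .
\]
For the Sherrington--Kirkpatrick (SK) model $\xi(q)=q^2/2$, this is the critical point $\beta_d=1$. For pure models, $\beta_d\sim\sqrt{2\log p/p}$ as $p\to\infty$; see \cite{AMS,EA}. The problem is to carry the functional inequalities of \cite{ABXY,AJKPV} all the way to this threshold.

\subsection{Our Results}

\paragraph{Fast mixing below $\beta_d$.} Let $\Var_i$ and $\Ent_i$ denote variance and entropy in $\sigma_i$ given the other spins.

\begin{theorem}\label{thm:main}
For every $\xi$ and $\bar\beta<\beta_d$ there are $C,c>0$ such that, for all large $n$ and each $\beta\le\bar\beta$, the following hold with probability at least $1-n^{-c}$ over $J$.
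\begin{enumerate}
\item For every $f:\{\pm1\}^n\to\mathbb R$,
\[\Var_\mu f\le C\sum_i\E_\mu\Var_if+e^{-cn}\|f\|_\infty^2.\]
\item For every $f\ge0$,
\[\Ent_\mu f\le C\log n\sum_i\E_\mu\Ent_if+e^{-cn}\|f\|_\infty.\]
\item There is a set $\Omega$ with $\mu(\Omega)\ge1-e^{-cn}$ with the following property. Let $\nu$ be a point mass in $\Omega$, or any law with $\nu\le e^{cn}\mu$. Then for $e^{-cn}\le\eps\le1$,
\[d_{\rm TV}(\nu P_t,\mu)\le\eps\qquad\text{whenever }t\ge C\log n\,\log(n/\eps).\]
\end{enumerate}
\end{theorem}

\begin{remark}[Tightness]
El Alaoui \cite{EA} proved that for each $\eps>0$ and all large $p$, the pure model shatters into well-separated clusters of exponentially small mass when $(1+\eps)\sqrt{2\log p/p}\le\beta\le(1-\eps)\sqrt{2\log2}$. Conclusion (1) fails there, so our range is optimal to leading order in $p$. We do not prove a converse for general fixed $\xi$.
\end{remark}

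\begin{remark}[What remains open]
For $p\ge3$, rare metastable states are expected to exist before $\beta_d$, so the exponentially small terms should be necessary; see \cite{BAJ,KW} for lower bounds on worst-case mixing. The factor $\log n$ in (2) is probably removable. The theorem does not cover a uniformly random start at the target temperature.
\end{remark}

\paragraph{Downstream applications.} Section~\ref{sec:app} gives two consequences, valid for all $\beta<\beta_d$.
\begin{itemize}
\item \textbf{Spectral independence.} The covariance matrix of $\mu$ has bounded operator norm.
\item \textbf{Sampling in nearly linear time.} Annealing from the uniform distribution through $O(1)$ temperatures samples $\mu$ to inverse-polynomial total variation error in $O(n\log^2n)$ updates.
\end{itemize}

\subsection{Techniques}

Local-to-global and localization arguments need to control pinned or tilted versions of $\mu$. These can undergo a phase transition before $\beta_d$ \cite{AMS}. We work instead with the heat kernel $K_t(x,y)=P_t(x,y)/\mu(y)$.

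\paragraph{A log-Sobolev inequality in the disorder.} Given two independent Gibbs samples $x,y$, the law of $J$ is strongly log-concave, because $\log Z$ is convex. So the entropy of $K_t$ is bounded by $\E|\nabla_J\log K_t|^2$ and a one-dimensional term for the overlap of $x$ and $y$. The gradient is an average over trajectories from $x$ to $y$. Each update contributes its entropy production, multiplied by a measure of how well the endpoints predict the current configuration. A static estimate bounds this predictability by the entropy of the kernel at earlier times. The resulting recursion is quadratic, and gives exponential decay once the entropy is small enough.

\paragraph{Where $\beta_d$ enters.} To start the recursion we show that the spin autocorrelation is integrable in time. We expand a spin in Hermite polynomials of the disorder, indexed by trees, and rewrite the leaves using an exact identity for heat-bath updates. The best such rewriting acts on squared norms by $q\mapsto\psi(\beta^2\xi'(q))$, the map that defines $\beta_d$.

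\subsection{Related Work}

For the SK model, rapid mixing was proved for $\beta<1/4$ in \cite{EKZ}, up to and slightly past $1/2$ in \cite{Wang,BLO}, and for all $\beta<1$, with cutoff, in \cite{OAI}. See also \cite{HLY,DHMR} on sampling. For that model \cite{OAI} is stronger than our conclusions (1) and (3). Our contribution concerns general mixtures, including those with a discontinuous transition.

For Ising models with $p\ge3$, the closest functional inequalities known to us are those of \cite{ABXY,AJKPV}. They allow external fields and have no error term. El Alaoui, Montanari and Sellke \cite{AMS} sample in Wasserstein distance, in a range that for pure models is $o(\beta_d)$ as $p\to\infty$. For spherical models, Huang, Mohanty, Rajaraman and Wu \cite{HMRW} proved weak Poincar\'e inequalities up to the stochastic localization threshold and used them to analyze annealing. Our sampler follows their scheme. On sparse random instances, annealing has recently been shown to work up to the reconstruction threshold \cite{SA,GSZ}.

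Several of our tools have precedents. Functional inequalities in the environment are central to quantitative homogenization \cite{GNO}. Section~\ref{sec:auto} combines the $H_{-1}$ condition of Kipnis and Varadhan \cite{KV}, Hermite dual certificates from low-degree estimation \cite{SchW,SoW}, and a counting step modeled on the analysis of trees in \cite{MSW}.

\section{Preliminaries}

Constants $C,c>0$ depend only on $\xi$ and $\bar\beta$ unless stated otherwise. All estimates are uniform in $\beta\le\bar\beta$, and $n$ is large in terms of all fixed parameters. The definition of $\beta_d$, applied to $\bar\beta$ and to a slightly larger value, together with $\psi<1$ and $\psi(s)\sim s$ at $0$, gives
\begin{equation}\label{eq:thr}
\psi(\bar\beta^2\xi'(q))<q\quad(0<q\le1),\qquad\bar\beta^2\xi''(0)<1 .
\end{equation}

\subsection{The Model and the Dynamics}

Put $\zeta=\beta^2\xi$ and $R(\sigma,\sigma')=\ip\sigma{\sigma'}/n$. We identify functions on the cube with their multilinear extensions. Let $a(\sigma)=(a_I\sigma_I)_I$, so that $H=\ip J{a(\sigma)}$, and let $b=a-\E_\mu a$. The local field is $h_i=\ip J{u_i}$, where $u_i=\partial_ia$. Each $u_i$ is a relabeled subvector of
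\[u(\sigma)=(a_{|S|+1}\sigma_S)_{1\le|S|<p_*},\]
where $a_p$ is the common value of $a_I$ for $|I|=p$. By direct counting,
\begin{equation}\label{eq:feat}
\ip{a(\sigma)}{a(\sigma')}=n\zeta(R)+O(1),\qquad\ip{u(\sigma)}{u(\sigma')}=\zeta'(R)+O(1/n),
\end{equation}
and the Jacobians of $a$ and $\sqrt n\,u$ have bounded operator norm on $[-1,1]^n$. If $V_i$ is supported on $\{I:i\in I\}$, then
\begin{equation}\label{eq:rows}
\Big|\sum_iV_i\Big|^2\le p_*\sum_i|V_i|^2 .
\end{equation}

Let $E_i$ be conditional expectation given $J$ and all spins but $\sigma_i$. The generator is $\mathcal L=\sum_i(E_i-1)$, and spin $i$ flips at rate $c_i=(1-\sigma_i\tanh h_i)/2$. Writing $\sigma^i$ for $\sigma$ with spin $i$ flipped, the Dirichlet form is
\[\cE(f)=\sum_i\E_\mu\Var_if=\tfrac12\sum_i\E_\mu\big[c_i\,(f(\sigma^i)-f(\sigma))^2\big].\]

\subsection{Planting}

Let $\bar Z=Z/\E Z$. The \emph{planted law} $\hat\PP$ has density $\bar Z$ with respect to $\PP$. Under either law, $(X_t)$ is the stationary chain given $J$. Under $\hat\PP$, a Gibbs sample $\sigma$ is uniform and $J-a(\sigma)$ is an independent standard Gaussian. The model is invariant under permutations of sites and under the \emph{gauge transformations} $J_I\mapsto\eta_IJ_I$, $\sigma_i\mapsto\eta_i\sigma_i$, for $\eta\in\{\pm1\}^n$.

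Let $\cC$ be the convex, invariant set of $J$ with $\max_\sigma\|\nabla^2H(\sigma)\|_\op\le C$. For a unit vector $v$, the variable $v^\top\nabla^2H(\sigma)v$ is centered Gaussian with variance $O(1/n)$. A net argument and $\E\bar Z^2\le e^{O(n)}$ therefore show that for large $C$, the complement of $\cC$ has probability at most $e^{-n}$ under both laws. By multilinearity the Hessian bound holds on $[-1,1]^n$. Hence on $\cC$ we have $|\nabla H|\le C\sqrt n$, $|H|\le Cn$ and $\min\mu\ge e^{-Cn}$.

\subsection{Functional Inequalities}

We use the entropy inequality $\E_\nu f\le\KL(\nu\|\rho)+\log\E_\rho e^f$ and two standard facts.

First, $f$ is subgaussian under $\rho$ with variance proxy $s$ if and only if $|\E_\nu f-\E_\rho f|\le\sqrt{2s\KL(\nu\|\rho)}$ for all $\nu$ \cite{BG}.

Second, a $\lambda$-strongly log-concave law on a convex set satisfies $\Ent f^2\le2\lambda^{-1}\E|\nabla f|^2$, and its $1$-Lipschitz functions are subgaussian with proxy $1/\lambda$ \cite{BGL}.

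\section{Integrability of the Autocorrelation}\label{sec:auto}

Let $\chi_n(t)=\hat\E R(X_0,X_t)$. By reversibility, $\chi_n$ is nonnegative and nonincreasing.

\begin{proposition}\label{prop:kv}
For each fixed $T$ and all large $n$, $\int_0^T\chi_n(t)\,dt\le C$, where $C$ does not depend on $T$.
\end{proposition}

The proposition follows from a decomposition of one spin. Norms in this section are in $L^2(\hat\PP)$.

\begin{lemma}\label{lem:dec}
For each $\eta>0$ and all large $n$, we can write $\sigma_1=r+\sum_ig_i$ with $E_ig_i=0$, $\|r\|\le\eta$ and $\sum_i\|g_i\|^2\le C$, where $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:kv}]
Let $f=\sum_ig_i$ and $F=\int_0^TP_tf\,dt$. Then $\ip fF=\sum_i\ip{g_i}{F-E_iF}\le(C\hat\E\cE(F))^{1/2}$. Also $\hat\E\cE(F)=\ip{f-P_Tf}F\le\ip fF$. Hence $\ip fF\le C$ and $\int_0^T\chi_n\le2C+2T\eta^2$. Take $\eta=T^{-1/2}$.
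\end{proof}

\paragraph{Hermite coordinates.} The vector $x=(J_I\sigma_I)$ has law $N((a_I),\mathrm{Id})$; call its density $\varphi$. Flipping $\sigma_i$ negates the coordinates $I\ni i$ of $x$. Thus $E_i[\sigma_1F(x)]=0$ if $F\varphi$ is odd under this reflection and $i\ne1$, or even and $i=1$.

We call the sets $I$ \emph{edges}. For a multiset $G$ of edges, we identify the formal monomial $z^G$ with the function $\sigma_1(-\partial)^G\varphi/\varphi$. These functions are orthogonal, with $\|z^G\|^2=G!$ in multi-index notation. The monomial $1$ represents $\sigma_1$. Put $y_i=\sum_{I\ni i}a_Iz_I$.

A \emph{tree} is built from the root $1$ by repeatedly attaching an edge that consists of one old vertex, the parent, and new vertices, its children. A \emph{leaf} is a vertex without children, and $\lf(T)$ is the number of leaves. If $i$ is a leaf of $T$ and $e$ is an even polynomial, then
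\begin{equation}\label{eq:null}
E_i\big[z^T\exp(-y_i)\,e(y_i)\big]=0 .
\end{equation}
Indeed, multiplication by $\exp(-y_i)$ translates $\varphi$ so that its mean vanishes on the edges containing $i$, which makes it even under the reflection. Each derivative in such an edge changes the parity. A leaf lies in exactly one edge of $T$, except for the root of the empty tree, which lies in none.

Call $M(y)=1-\exp(-y)e(y)$, with $e$ an even polynomial, a \emph{rule}. Set $\Theta_M(s)=\sum_kM^{(k)}(0)^2s^k/k!$.

\begin{lemma}\label{lem:rules}
There are rules $M_1,\dots,M_\ell$ such that the sequence $q_0=1$, $q_j=\Theta_{M_j}(\bar\beta^2\xi'(q_{j-1}))$ satisfies $(\ell+1)q_\ell\le1/4$.
\end{lemma}

\begin{proof}
Let $h\sim N(s,s)$ and $\phi(h)=1-\exp(-h)e_0(h)$, with $e_0$ an even polynomial. Then
\[M(y):=\E\phi(h+y)=1-\exp(-y-s/2)\,\E_{w\sim N(0,s)}e_0(y+w)\]
is a rule, and $\Theta_M(s)=\E\phi(h)^2$ by Parseval's identity. Now $1-\tanh h=\exp(-h)/\cosh h$, and $\exp(-2h)$ is the density of $N(-s,s)$ with respect to $N(s,s)$. Even polynomials approximate $1/\cosh$ in $L^2(N(-s,s)+N(s,s))$. So $\Theta_M(s)$ can be made arbitrarily close to $\psi(s)$.

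By \eqref{eq:thr}, finitely many rules bring $q_j$ as close to $0$ as we wish. From then on use $M=1-\exp(-y)$, for which $\Theta_M(s)=\exp(s)-1$. Since $\bar\beta^2\xi''(0)<1$, the sequence then decays geometrically.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
\emph{Rewriting one leaf.} Fix a tree $T$ and a leaf $v$. We grow a subtree $U$ below $v$, initially with no edges. We process its vertices of depth less than $\ell$ below $v$ in order of depth, and then of label. To process $i$ at depth $d$, put $M=M_{\ell-d}$ and write
\[
z^{T+U}=z^{T+U}(1-M(y_i))+z^{T+U}\sum_SM^{(|S|)}(0)\frac{a^S}{S!}z^S ,
\]
where $S$ ranges over multisets of edges containing $i$. The first term is annihilated by $E_i$, by \eqref{eq:null}, and we set it aside. Call $S$ \emph{clean} if the sets $I\setminus\{i\}$, $I\in S$, are disjoint from each other and from $T+U$. For clean $S$ we continue with $U+S$. The remaining terms are set aside as errors. This process terminates, and gives
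\begin{equation}\label{eq:exp}
z^T=\sum_U\theta(U)z^{T+U}+\sum_ig_i^{T,v}+r^{T,v},\qquad E_ig_i^{T,v}=0 .
\end{equation}
Here $\theta(U)$ is $a^U$ times one factor $M_{\ell-d}^{(k)}(0)$ for each vertex of depth $d<\ell$ with $k$ child edges. Drop the disjointness constraints and use $\sum_{I\ni i}a_I^2q^{|I|-1}\le\bar\beta^2\xi'(q)$. Induction on the depth then gives
\begin{equation}\label{eq:tree}
\sum_U\theta(U)^2\le q_\ell,\qquad\sum_UA^{|U|}a^{2U}\le C_A\quad\text{for every fixed }A,
\end{equation}
where both sums are over subtrees of height at most $\ell$.

Expand $g_i^{T,v}$ and $r^{T,v}$ in monomials. In each, split the last multiset $S$ into a maximal clean part, which we add to $U$, and a remainder $B$. The terms are then indexed without repetition by triples $(U,i,B)$. Every edge of $B$ contains $i$ and another vertex of $T+U$, and $B\ne\emptyset$ for the errors. Since $|M_j^{(k)}(0)|\le C2^k$, the coefficients satisfy
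\[|\theta(U,i,B)|\le C^{1+|U|+|B|}a^{U+B}/B!.\]

\emph{One round.} Let $F=\sum_Tf_Tz^T$ be supported on trees with at most $n^{1/4}$ edges. Apply \eqref{eq:exp} to each $T$, averaging over its leaves. This gives $F=F'+\sum_ig_i+r$, with $F'$ supported on trees. For every tree $T'$,
\begin{equation}\label{eq:count}
\sum_{(T,v,U):\,T+U=T'}\frac1{\lf(T)}\le\ell+1 .
\end{equation}
To see this, note that $v$ determines $T$ and $U$, and that $v$ has height at most $\ell$ in $T'$. If $k$ vertices have a given height, none is a descendant of another, so each of the corresponding trees $T$ has at least $k$ leaves.

Cauchy--Schwarz, \eqref{eq:tree} and \eqref{eq:count} give $\|F'\|^2\le(\ell+1)q_\ell\|F\|^2\le\|F\|^2/4$. They also show that $\sum_T(1+|T|)f_T^2$ grows by at most a constant factor.

For the other terms, put $h=|T|+|U|+1$ and $w=(1+p_*|U|)(2h)^{|B|}$. If $G=T+U+B$, then $G!=B!\binom GB$, and $\sum_{B\le G,|B|=k}\binom GB=\binom{|G|}k\le h^k$. There are at most $1+p_*|U|$ choices of $i$. So by \eqref{eq:count}, the sum of $\binom GB/(w\lf(T))$ over all ways to obtain $G$ is at most $2(\ell+1)$. Applying Cauchy--Schwarz to the coefficient of each $z^G$,
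\[
\sum_i\|g_i\|^2\le2(\ell+1)\|F\|^2\max_{T,v}\sum_{(U,i,B)}w\,B!\,\theta(U,i,B)^2 .
\]
The same bound holds for $\|r\|^2$ with the sum restricted to $B\ne\emptyset$.

The edges allowed in $B$ satisfy $\sum a_I^2\le Ch/n$. So the sum over $B$ is at most $C^{1+|U|}a^{2U}\exp(Ch^2/n)$, and the last factor becomes $\exp(Ch^2/n)-1$ when $B\ne\emptyset$. Since $|T|\le n^{1/4}$ and $|U|\le n$, these two factors are at most $C^{1+|U|}$ and $n^{-1/2}C^{1+|U|}$ respectively. By \eqref{eq:tree},
\[\sum_i\|g_i\|^2\le C\|F\|^2,\qquad\|r\|^2\le Cn^{-1/2}\|F\|^2.\]

\emph{Iteration.} Start from $F=1$ and run $k$ rounds. Before each round, move the trees with more than $n^{1/4}$ edges into the error; their squared norm is at most $C^kn^{-1/4}$. The norms of the families $(g_i)$ decay geometrically from round to round. The final $F$ and all the errors have total norm at most $2^{-k}+o(1)$.
\end{proof}

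\section{Concentration and Static Estimates}

\subsection{Concentration for the Dynamics}

Call $G:\{\pm1\}^n\to\mathbb R$ \emph{regular} if $|\nabla G|\le1$ and $|G(\sigma)-G(\sigma')|\le|\sigma-\sigma'|$ on the cube. For unit vectors $\theta$, examples are $\ip\theta\sigma$ and $c\sqrt n\ip\theta u$. Another is $n^{-1/2}$ times the Hamming distance to a set.

\begin{lemma}\label{lem:conc}
Let $J\in\cC$ and let $G$ be regular. Under $P_t(x,\cdot)$, the function $G$ is subgaussian with proxy $e^{C(1+t)}$. Moreover, $J\mapsto P_tG(x)$ is $e^{C(1+t)}$-Lipschitz on $\cC$.
\end{lemma}

\begin{proof}
Write $m_i=\tanh h_i$, $H_{ij}=\partial_{ij}H$ and $F=P_tG$. Since $\mathcal LF=\sum_i(m_i-\sigma_i)\partial_iF$,
\[
\partial_j\mathcal LF=\mathcal L\partial_jF-\partial_jF+\sum_{i\ne j}(\partial_jm_i)(\partial_iF-2\sigma_j\partial_{ij}F).
\]
We have $\partial_jm_i=(1-m_i^2)H_{ij}+O(H_{ij}^2)$, so this matrix has bounded operator norm. Also $|\partial_jm_i|\le Cc_i|H_{ij}|$. Therefore
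\[
(\partial_t-\mathcal L)|\nabla F|^2\le C|\nabla F|^2+\sum_{i,j}c_i\big(C|H_{ij}\,\partial_jF\,\partial_{ij}F|-4(\partial_{ij}F)^2\big)\le C'|\nabla F|^2 ,
\]
and $|\nabla P_tG|\le e^{Ct}$. Now let $X'$ be any process started at $x$ whose vector of flip rates is $c(X'_s)+\Delta_s$. By Dynkin's formula,
\begin{equation}\label{eq:dynkin}
|\E G(X'_t)-P_tG(x)|\le2e^{Ct}\int_0^t\E|\Delta_s|\,ds .
\end{equation}
Changing $J$ to $J'$ gives $|\Delta_s|\le C|J-J'|$. This proves the Lipschitz bound.

Next, let $\nu$ be a law of full support with $\KL(\nu\|P_t(x,\cdot))=D$. Reweight the path law by the density of $\nu$ at time $t$. The new process $X$ has flip rates $\tilde c_i$ and path relative entropy $D$, so $\E\int_0^t\sum_i(\sqrt{\tilde c_i}-\sqrt{c_i})^2ds\le D$. With $\hat c_i=\min(\tilde c_i,2)$, this gives
\[\E\int_0^t\Big(|\hat c-c(X_s)|^2+\sum_i(\tilde c_i-\hat c_i)\Big)ds\le CD.\]
Mark each flip with probability $1-\hat c_i/\tilde c_i$. Let $X'_i$ follow $X_i$ until its first marked flip, skip that flip, and afterwards flip on its own at rate $c_i(X')$. Then $\E|X_s-X'_s|^2\le CD$ and $|\Delta_s|\le|\hat c-c(X_s)|+C|X_s-X'_s|$. By \eqref{eq:dynkin}, $|\E_\nu G-P_tG(x)|\le e^{C(1+t)}\sqrt D$. This is the required subgaussian bound.
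\end{proof}

\subsection{Overlap versus Entropy}

For configurations $\sigma^{(1)},\dots,\sigma^{(k)}$ with overlaps $R_{ll'}$, put $S=\sum_{l<l'}R_{ll'}^2$ and $\Xi=\sum_{l<l'}\ip{a(\sigma^{(l)})}{a(\sigma^{(l')})}$. There are $\eps_0,c_0>0$ such that, for all $k\ge2$ and all functions $F$ of the $k$ configurations,
\begin{equation}\label{eq:rep}
\E[\bar Z^k\mu^{\otimes k}(F)]=\E_{\rm unif}[e^\Xi F],\qquad\E_{\rm unif}[e^{(1+c_0)\Xi+c_0nS};\,S\le3\eps_0^2]\le e^{Ck^2}.
\end{equation}
The identity is a Gaussian integral. For the inequality, $\zeta''(0)<1$ bounds the exponent by $\lambda nS/2+Ck^2$, where $\lambda(1+3\eps_0)<1$. Integrate out one configuration at a time, using $\E_{\rm unif}e^{\sigma^\top A\sigma/2}\le\det(\mathrm{Id}-A)^{-1/2}$. Here $A=\frac\lambda n\sum_{l<k}\sigma^{(l)}\sigma^{(l)\top}$ has rank below $k$ and norm at most $\lambda(1+3\eps_0)$.

\begin{lemma}\label{lem:rs}
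For every $\eps>0$ there is $c_\eps>0$ such that $\E\mu^{\otimes2}(|R|>\eps)\le e^{-c_\eps n}$ under both laws. Also $\E\bar Z^{-k}\le e^{Ck^2}$ for $k\ge1$. In particular, $\PP(A)\le C\hat\PP(A)^{1/2}$ for every event $A$.
\end{lemma}

\begin{proof}
Under $\hat\PP$, the variable $n^{-1/2}|(P_\tau\sigma)(X_0)|$ has second moment $\chi_n(2\tau)\le C/\tau$. By Lemma~\ref{lem:conc} it is $O_\tau(n^{-1/2})$-Lipschitz in $J\in\cC$. So for large fixed $\tau$, it is below $\eps/2$ except with exponentially small probability. On that event, and for any fixed $y$, Lemma~\ref{lem:conc} makes $|R(X_\tau,y)|>\eps$ exponentially unlikely. This proves the planted overlap bound.

By \eqref{eq:rep}, $\hat\E[\bar Z\mu^{\otimes2}((1+nR^2)1_{|R|\le\eps_0})]\le C$. Also $\hat\PP(\bar Z<1/10)\le1/10$, and $|\nabla_J\log Z|^2\le C\mu^{\otimes2}(1+nR^2)$. So the set
\[A_0=\{J:\ 1/10\le\bar Z\le C,\ |\nabla_J\log Z|\le C\}\]
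has $\hat\PP(A_0)\ge1/2$, and hence $\PP(A_0)\ge c$. Following Talagrand \cite{Tal}, convexity gives $\log\bar Z\ge-C-C\operatorname{dist}(J,A_0)$. Gaussian concentration now bounds the negative moments. Cauchy--Schwarz gives the last claim, which transfers the overlap bound to $\PP$.
\end{proof}

The next estimate is linear in the entropy. This is what will make our recursion quadratic.

\begin{lemma}\label{lem:static}
With probability at least $1-e^{-cn}$, every law $\nu$ on the cube satisfies, with $D=\KL(\nu\|\mu)$,
\[
\|\E_\nu uu^\top\|_\op\le C(D/n+n^{-1/2}),\qquad|\E_\nu a|^2+|\E_\nu b|^2\le C(D^2/n+1).
\]
\end{lemma}

\begin{proof}
Let $s\le\eps_0^2$. Suppose that $k$ configurations have $S>s$ and all overlaps at most $\eps_0$ in absolute value. Then a minimal subfamily with $S>s$ has $S\le3\eps_0^2$: either it is a pair, or its pairs are covered by three proper subfamilies. Take a union bound over subfamilies, and remove the factor $\bar Z^k$ in \eqref{eq:rep} by Cauchy--Schwarz and Lemma~\ref{lem:rs}. This gives $\E\mu^{\otimes k}(S>s)\le e^{Ck^2-cns}$.

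Integrating and applying Markov's inequality, for any fixed $c'>0$ we get that with probability at least $1-e^{-c'n}$,
\[\log\mu^{\otimes k}(e^{cn\min(S,1)})\le Ck^2+c'n\qquad\text{for all }k\ge2.\]

Let $\Sigma=\E_\nu\sigma\sigma^\top/n$, $\varrho=\|\Sigma\|_F$ and $k=\lceil2/\varrho\rceil$. Under $\nu^{\otimes k}$ we have $\E R_{12}^2=\varrho^2$ and $\E R_{12}^2R_{13}^2\le\|\Sigma\|_\op\varrho^2\le\varrho^3$. Hence $\E S\ge1$ and $\E S^2\le C$, so $\E\min(S,1)$ is at least an absolute constant. For small $c'$, the entropy inequality gives $cn\le kD+Ck^2$. Thus $\varrho\le C(D/n+n^{-1/2})$.

Finally, \eqref{eq:feat} gives $\|\E_\nu uu^\top\|_F\le C(\varrho+1/n)$ and $|\E_\nu a|^2\le C(n\varrho^2+1)$. The case $\nu=\mu$ handles the centering in $b$.
\end{proof}

\subsection{A Log-Sobolev Inequality for Two Samples}

From now on $J$ is conditioned to lie in $\cC$. Let $\QQ$ be the joint law of $J$ and two independent samples $x,y\sim\mu$. The following replica computations are proved in Appendix~\ref{app}.

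\begin{lemma}\label{lem:replica}
There is $\eps_1>0$ for which the following hold.
\begin{enumerate}
\item If $|R(x,y)|\le\eps_1$, then $\QQ(x,y)$ is within constant factors of $4^{-n}e^{n\zeta(R)}$, and $\E_\QQ[c_i(x)\mid x,y]\ge c$.
\item With probability at least $1-n^{-c}$, we have $\|\Cov_\mu(a)\|_\op\le n^{-c}$.
\end{enumerate}
\end{lemma}

We shrink $\eps_1$ so that $\eps_1\le1/2$ and $\zeta''\le1-c$ on $[-\eps_1,\eps_1]$.

\begin{lemma}\label{lem:lsi}
Let $0<G(J,x,y)\le e^{Cn}$ be $C^1$ in $J$ and invariant under permutations and gauge transformations. Suppose that $\E_\QQ G^2=1$ and $\alpha:=\E_\QQ[1+G^2;|R|>\eps_1]\le1/2$. Then
\[
\Ent_\QQ G^2\le C\big(\E_\QQ|\nabla_JG|^2+\E_\QQ\cE(G(J,\cdot,y))+n\alpha\big).
\]
\end{lemma}

\begin{proof}
Given $x,y$, the density of $J$ is proportional to
\[1_\cC\exp\big(-|J|^2/2+\ip J{a(x)+a(y)}-2\log Z\big),\]
which is $1$-strongly log-concave. So $\E\Ent(G^2\mid x,y)\le2\E|\nabla_JG|^2$. It remains to bound the entropy of $g^2=\E[G^2\mid x,y]$, which is a function of $R$.

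Recall that $\Ent g^2=\inf_{s>0}\E[g^2\log(g^2/s)-g^2+s]$, and that the integrand is nonnegative. Take $s=\E[g^2\mid|R|\le\eps_1]$. The region $|R|>\eps_1$ then contributes $O(n\alpha)$. On the other region, Lemma~\ref{lem:replica} and Stirling's formula show that the law of $R$ is within constant factors of a discretized $cn$-strongly log-concave law. Extend $g$ to be constant on the middle half of each grid cell and linear in between. The one-dimensional log-Sobolev inequality bounds the contribution of this region by
\[C\,\E\sum_i(g(x^i,y)-g(x,y))^2,\]
where only pairs with both overlaps in $[-\eps_1,\eps_1]$ are counted.

Let $g_i^2=\E[c_iG^2\mid x,y]/\E[c_i\mid x,y]$. By detailed balance, $g_i(x,y)$ and $g_i(x^i,y)$ are $L^2$ norms with respect to the same law of $J$. Hence
\[(g_i(x^i,y)-g_i(x,y))^2\le C\,\E[c_i\,(G(J,x^i,y)-G(J,x,y))^2\mid x,y].\]
Also $|g_i-g|\le Cg^{-1}|\Cov(c_i,G^2\mid x,y)|$. The map $J\mapsto(c_i)_i$ is $C$-Lipschitz, so subgaussianity gives $\sum_i(g_i-g)^2\le C\Ent(G^2\mid x,y)$. The triangle inequality finishes the proof.
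\end{proof}

\section{Decay of the Heat Kernel}

A \emph{block} is a run of the dynamics for time $t_0$, conditioned on every clock ringing at most $N$ times. Its transition operator $Q$ is self-adjoint in $L^2(\mu)$, because the law of the clocks is invariant under time reversal. Let $L_m(x,y)=Q^m(x,y)/\mu(y)$. The main work is the following estimate.

\begin{theorem}\label{thm:kernel}
There are $t_0,N\le C$ and an even $m\le C\log n$ such that, with probability at least $1-n^{-c}$,
\[L_m=1+L'+L'',\qquad\|L'\|_{L^3(\mu\otimes\mu)}\le n^{-c},\qquad\|L''\|_{L^1(\mu\otimes\mu)}\le e^{-cn}.\]
\end{theorem}

We prove this in Sections~\ref{sec:score}--\ref{sec:log}, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:pf}.

\subsection{Differentiating in the Disorder}\label{sec:score}

Consider a stationary trajectory of heat-bath updates whose clocks have a law not depending on $J$. Paths always include the clock rings. Let $W$ consist of $J$ and the endpoints $x,y$, and let $K(W)$ be the density of $y$ given $(J,x)$ with respect to $\mu$. We call the law of the path given $W$ the \emph{bridge}. Let $V$ be the configuration at a fixed intermediate time.

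By detailed balance, $K$ is an integral over paths of the product of three factors: $1/\mu(V)$, the update probabilities from $x$ forward to $V$, and those from $y$ backward to $V$. An update that sets spin $i$ to $s$ has logarithmic gradient $(s-\tanh h_i)u_i$. Let $\omega$ be the conditional mean of $s-\tanh h_i$ given $W$ and the path up to that ring, read in the direction of travel. Then
\begin{equation}\label{eq:score}
\nabla_J\log K=\E\Big[-b(V)+\sum_{\text{updates from }x}\omega u_i+\sum_{\text{updates from }y}\omega u_i\ \Big|\ W\Big].
\end{equation}
For a segment starting at either endpoint, let $I(W)$ be the relative entropy of the bridge on that segment with respect to the unconditioned dynamics from the same endpoint. The chain rule and Pinsker's inequality give
\begin{equation}\label{eq:pinsker}
\E\Big[\sum_{\text{updates in the segment}}\omega^2\ \Big|\ W\Big]\le2I(W).
\end{equation}

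\subsection{Bounded Times}

Here we use ordinary Glauber dynamics. Let $\cM(t)=\E\log K_t(X_0,X_t)=\Ent_\QQ K_t$. It is nonincreasing and at most $n\log2$.

\begin{proposition}\label{prop:start}
For all $A,t_*$ there is $T_*$ such that, for all large $n$, some integer $t_0\in[t_*,T_*]$ satisfies $\cM(t_0)\le t_0^{-A}n$.
\end{proposition}

We first turn a bound on $\cM$ into a tail bound, using a blowing-up argument as in \cite{Mar}.

\begin{lemma}\label{lem:tail}
Let $t$ be bounded and fix $\eps\in(0,1)$. If $\cM(t)\le\eps n$, then
\[\PP\big(\log K_t(X_0,X_t)>10\eps n\big)\le C\exp(-e^{-C(1+t)}\eps^4n).\]
\end{lemma}

\begin{proof}
For a nonempty set $B$, let $d_B$ be the Hamming distance to $B$ divided by $n$. Define
\[\phi(J,X_0)=\min_B\big\{P_td_B(X_0)+(10\eps+n^{-1}\log\mu(B))_+\big\}.\]
This function is gauge invariant and $e^{C(1+t)}n^{-1/2}$-Lipschitz in $J$. So it concentrates under $\hat\PP$, and under $\PP$ by Lemma~\ref{lem:rs}.

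Let $\eta=c\eps^2$ with $c$ small, and suppose that $\phi\le\eta$. For the minimizing $B$, the set $\{d_B\le2\eta\}$ has $P_t(X_0,\cdot)$-mass at least $1/2$. Its $\mu$-mass is at most $e^{-10\eps n+C\sqrt\eta n}$, since $|\nabla H|\le C\sqrt n$. Hence $\KL(P_t(X_0,\cdot)\|\mu)\ge3\eps n$, which happens with probability at most $1/3$.

By concentration, $\phi\ge\eta/2$ outside an event of the stated probability. Now take $B=\{y:K_t(X_0,y)>e^{10\eps n}\}$, which has $\mu(B)\le e^{-10\eps n}$. If it is nonempty, then $P_td_B(X_0)\ge\eta/2$, and Lemma~\ref{lem:conc} bounds $P_t(X_0,B)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
Suppose not. Then along some sequence of $n$ and $\beta$, the limits $\sm(T)=\lim\cM(T)/n$ and $\chi(T)=\lim\chi_n(T)$ exist at all integers, and $\sm(T)\ge T^{-A}$ for $T\ge t_*$. By Proposition~\ref{prop:kv},
\[\eta_\tau:=\tau^{-1}+\sum_{v\ge2\tau}\chi(v)\longrightarrow0\qquad(\tau\to\infty).\]
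Fix integers $T\gg\tau$, and put $T'=\lfloor T/3\rfloor$ and $\Delta=\sm(T')-\sm(T)$. Choose $t\in[T-1,T]$ with $-\cM'(t)\le\cM(T-1)-\cM(T)$. We use \eqref{eq:score} with $V=X_{t/2}$. By symmetry it is enough to treat the first half. Cut it into windows $[j,j+1]\cap[0,t/2]$.

For the segment $[0,s]$ we have $I(W)=\E[\log K_{t-s}(X_s,X_t)\mid W]-\log K_t$, which has mean $\cM(t-s)-\cM(t)$. Below, $I$ refers to $s=t/2$. We have $\PP(\log K_t<-\sqrt n)\le e^{-\sqrt n}$. Together with Lemma~\ref{lem:tail}, this shows that both $I$ and $\KL(\mathrm{Law}(V\mid W)\|\mu)$ are at most $(C\sm(T')+o(1))n$ with probability $1-o(1)$.

\emph{Step 1: the biases.} Let $\omega_1,\omega_2,\dots$ belong to the successive updates of one site in one window. Then $(\sum_k|\omega_k|)^2\le2\sum_kk^2\omega_k^2$. Given a ring at time $s$, its $\omega$ is a function of $(J,X_{s-},X_t)$. This triple is independent of the earlier rings, because every update preserves $\mu$. So the weights $k^2$ cost only a constant factor in expectation.

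Let $B_i$ be the sum of $(\sum_k|\omega_k|)^2$ over the windows, for site $i$. By \eqref{eq:pinsker}, $\E\sum_iB_i\le C\E I$. The same argument and \eqref{eq:rows} show that the updates in $[0,\tau]$ contribute at most $C\tau(\cM(t-\tau)-\cM(t))$ to $\E|\nabla_J\log K_t|^2$.

\emph{Step 2: predictability.} Define
\[\Gamma(W)=\sup_{|\theta|=1}\E\Big[\sum_{j\ge\tau}\ \sup_{s\text{ in window }j}\ip\theta{u(X_s)}^2\ \Big|\ W\Big]\le CT.\]
We claim that, with an error tending to $0$ in probability,
\begin{equation}\label{eq:gamma}
\Gamma\le C\eta_\tau+C_\tau I/n+o(1).
\end{equation}
It suffices to take $s$ on a fixed fine grid, because $|u(X_s)-u(X_{s'})|^2$ is at most $C/n$ times the number of rings between $s$ and $s'$. For $s$ in window $j$, write
\[u(X_s)=v_s+w_s,\qquad v_s=(P_{s-j+\tau}u)(X_{j-\tau}).\]
Under the unconditioned dynamics, and given the past up to time $j-\tau$, the variable $\ip\theta{w_s}$ is centered and subgaussian with proxy $C_\tau/n$. The entropy inequality gives $\E[\max_s\ip\theta{w_s}^2\mid W]\le C_\tau(\iota_j+O(1))/n$. Here $\iota_j$ is the part of $I$ accumulated in $[j-\tau,j+1]$, and $\sum_j\iota_j\le(\tau+1)I$.

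For $s,s'$ in windows $j\le l$, the product $\ip{v_s}{v_{s'}}$ concentrates around its planted mean. To see this, apply Lemma~\ref{lem:conc} first to the dynamics given $(J,X_{j-\tau})$, and then to the Gaussian disorder; Lemma~\ref{lem:rs} transfers the result to $\PP$. In the same way, $R(X_0,X_r)$ concentrates around $\chi_n(r)$. By reversibility and \eqref{eq:feat}, the planted mean of the product is $\zeta'(\chi_n(r))+o(1)$ for some $r\ge2\tau+l-j$. So for any choice of one grid point in each window, the Gram matrix of the $v_s$ has absolute row sums at most $C\eta_\tau+o(1)$. This bounds $\sum\ip\theta{v_s}^2$ and proves \eqref{eq:gamma}.

\emph{Step 3: the recursion.} By Cauchy--Schwarz, the updates of site $i$ in $[\tau,t/2]$ satisfy
\[\Big|\E\Big[\sum\omega u_i\ \Big|\ W\Big]\Big|^2\le\Gamma\,\E[B_i\mid W].\]
Also $|\E[a(V)\mid W]|^2\le\sum_i|\E[V_iu_i(V)\mid W]|^2\le n\Gamma$, and Lemma~\ref{lem:static} gives a second bound on this term. Events of probability $o(1)$ contribute $o(n)$, since $B_i$ is at most four times the square of a Poisson variable.

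Apply Lemma~\ref{lem:lsi} to $G=\sqrt{K_t}$. Its Dirichlet form is at most $-\cM'(t)$. For large $T$ we have $\alpha=o(1)$, because $\chi(T)\to0$. Letting $n\to\infty$ gives
\[
\sm(T)\le C_\tau\big(\sm(T-\tau-1)-\sm(T)\big)+\big(C\eta_\tau+C_\tau\sm(T')\big)\Delta+C\min\{\sm(T')^2,\ \eta_\tau+C_\tau\Delta\}.
\]
Letting $T\to\infty$ and then $\tau\to\infty$ shows that $\sm(T)\to0$. So for each $\tau$ and all large $T$,
\[(1+C_\tau)\sm(T)\le C_\tau\sm(T-\tau-1)+C\eta_\tau\sm(T').\]
Choose $\tau$ with $C\eta_\tau4^{A+1}\le1/2$. Induction gives $\sm(T)=O(T^{-A-1})$, a contradiction.
\end{proof}

\subsection{Logarithmic Times}\label{sec:log}

To obtain exponentially small errors we need higher moments of the kernel. Reweighting by the kernel destroys the independence used in Step 1 above. This is why blocks have a cap on the number of rings.

For $\delta\in(0,1]$, $q\in\{1,4\}$ and $M\ge1$, define
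\[
\Psi(v)=\int_0^vq\min(s,M)^{q-1}ds,\quad\Phi(v)=\Psi(v^{1+\delta}),\quad\kappa=\frac{q(1+\delta)-1}\delta,\quad\cR_l=\frac1\delta\log\E_\QQ\Phi(L_l).
\]
By convexity, $\cR_l$ is nonnegative and nonincreasing. For $q=1$ it is a R\'enyi divergence, and $\kappa=1$.

\begin{proposition}\label{prop:boot}
There are constants $A_0,N_0$ with the following property. Fix $t_0\ge1$, $N\ge\max(N_0,t_0)$, $\delta$, $q$, an integer $m_1\ge1$ and $0<\eps\le(\kappa Nm_1)^{-A_0}$. Put $M=e^{\delta\eps n/3}$. If $\E_\QQ L_{m_1}^{1+2\delta}\le e^{\delta\eps n}$, then
\[\cR_l\le ne^{-\gamma l}+C_*\qquad(m_1\le l\le\log^2n),\]
where $\gamma,C_*>0$ do not depend on $n$.
\end{proposition}

\begin{proof}
In this proof $C$ and $c$ do not depend on the fixed parameters. Let $4m_1+4\le m\le\log^2n$, and run blocks $0,\dots,m$.

We place the left endpoint at a time $s\in[1/4,1/2]$ in block $0$. We add to $W$ the vector $k$ of ring counts up to time $s$. This vector is independent of $(J,X_s)$ and has a product law $\pi^{\otimes n}$. Let $L$ be the density of $W$ with respect to $\QQ'=\QQ\otimes\pi^{\otimes n}$. Formula \eqref{eq:score} holds for $L$. By Jensen's inequality, $Z_s=\E_{\QQ'}\Phi(L)$ is nondecreasing in $s$ and lies in $[e^{\delta\cR_{m+1}},e^{\delta\cR_m}]$. Choose $s$ with $Z_s'/Z_s\le4\delta(\cR_m-\cR_{m+1})$.

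Let $\Pi=\Phi(L)\QQ'/Z_s$ and $\cK=\KL(\Pi\|\QQ')$. Since $\KL(\Pi\|L\QQ')\ge0$ and $\Phi(v)\le v^{1+\kappa\delta}$,
\begin{equation}\label{eq:K}
\cR_{m+1}/\kappa\le\E_\Pi\log L\le\cK,\qquad\E_\Pi\log^+L\le\cK+1 .
\end{equation}
The hypothesis and $\Phi(v)\le4M^3v^{1+\delta}$ give $\cR_l\le3\eps n$ for $l\ge m_1$, and $\Pi(\log L>3\eps n)\le4e^{-\delta\eps n}$. Off the last event, $d\Pi/d\QQ'\le e^{24\eps n}$. Since $\eps$ is small, it follows that $|R|\le\eps_1$ and the conclusion of Lemma~\ref{lem:static} hold outside an event of exponentially small $\Pi$-probability.

\emph{Step 1: the log-Sobolev inequality.} We have $1\le v\Phi'/\Phi\le8$ and $\Phi''\ge\delta\Phi/v^2$. Taylor's formula, treating separately the case $v'/v\in[1/2,2]$, gives
\[\Phi(v')-\Phi(v)-\Phi'(v)(v'-v)\ge c\delta\big(\sqrt{\Phi(v')}-\sqrt{\Phi(v)}\big)^2.\]
A clock with count $k_i<N$ rings at rate
\[\lambda=\frac{\PP(\mathrm{Poisson}(t_0-s)\le N-k_i-1)}{\PP(\mathrm{Poisson}(t_0-s)\le N-k_i)}\in\Big[\frac1{1+t_0},1\Big].\]
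For fixed $J$ and $y$, the process $L$ is a martingale in $s$ under the dynamics. Let $G=(\Phi(L)/Z_s)^{1/2}$, and let $x'$ be $x$ with spin $i$ resampled. Then
\[
\sum_i\E_{\QQ'}\big[1_{k_i<N}\,(G(x',k+e_i)-G(x,k))^2\big]\le\frac{CN}\delta\frac{Z_s'}{Z_s}\le CN(\cR_m-\cR_{m+1}).
\]
The ratios $\pi(k_i+1)/\pi(k_i)=s\lambda/(k_i+1)$ lie in $[cN^{-2},1]$, and $x_i,x'_i$ are conditionally independent. So the left side controls, up to a constant, both the Glauber form of $G$ in $x$ and its nearest-neighbor form in $k$.

The measure $\pi$ is decreasing, so its Poincar\'e constant is at most $N^2$. Its log-Sobolev constant is then at most $CN^2\log(1/\min\pi)\le CN^4$ \cite{DSC}. Tensorize over $k$, and apply Lemma~\ref{lem:lsi} to $(\E_kG^2)^{1/2}$. This gives
\begin{equation}\label{eq:step1}
\cK\le C\,\E_\Pi|\nabla_J\log L|^2+CN^5(\cR_m-\cR_{m+1})+n^{-1}.
\end{equation}

\emph{Step 2: entropy of the bridge.} For $0\le j<m$, let $I_j$ and $I_j^*$ be the quantities $I(W)$ for the first and last $j+1$ blocks. Put $D_j=\cR_{m-j-1}-\cR_{m+1}$.

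On either segment the bridge has density $F/L$ with respect to the unconditioned dynamics, where $F$ is the kernel of the rest of the path. Writing $\E_0$ for the unconditioned expectation, Jensen's inequality gives $\E_0F^{1+\delta}\ge L^{1+\delta}e^{\delta I}$. Since $\Psi$ is convex, increasing and zero at $0$, it follows that $\E_0\Phi(F)\ge e^{\delta I}\Phi(L)$. Integrating,
\[\E_\Pi e^{\delta I_j}\le e^{\delta D_j},\qquad\E_\Pi e^{\delta I^*_j}\le e^{\delta D_j}.\]
So $I_j$ and $I_j^*$ have $\Pi$-mean at most $D_j$. They are all at most $D_j+\log^2n$ outside an event of superpolynomially small probability. We may discard such events, as $|\nabla_J\log L|^2\le CnN^2m^2$ always.

\emph{Step 3: the gradient.} Let $h=\lfloor m/2\rfloor$, and let $V$ be the configuration at the end of block $h$. For $1\le j\le h$, the bridge on block $j$ has relative entropy $I_j+I^*_{m-j}+\log L$ with respect to the \emph{stationary} law of a block. By Step 2, this is at most
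\begin{equation}\label{eq:blockinfo}
2\cR_{j-1}+\log^+L+2\log^2n .
\end{equation}
Under the stationary law, the configuration at any time determined by the clocks has law $\mu$. We can therefore apply Lemma~\ref{lem:static} at each of the at most $N$ rings of a site, using the end of the block in place of a missing ring.

Put $\rho_j=1$ for $j\le m_1$ and $\rho_j=\cR_{j-1}/n$ otherwise. By Cauchy--Schwarz, \eqref{eq:rows} and \eqref{eq:pinsker}, block $j$ contributes to \eqref{eq:score} a vector of squared norm at most
\[CN\big(\rho_j+n^{-1}\log^+L+n^{-1/2}\big)I_j .\]
The same holds from the right endpoint, with $I_j^*$. Let $\mathsf B=\E_\Pi|\E[b(V)\mid W]|^2$. Sum over the blocks, using Cauchy--Schwarz with weights $(j+1)^2$. By \eqref{eq:K} and \eqref{eq:step1},
\begin{equation}\label{eq:master}
\cK\le CN^5\sum_{j=0}^h(j+1)^2\rho_jD_j+CNm^3\Big[\frac{\cR_{h-1}}{\sqrt n}+\Big(\frac{\cR_{h-1}}n+\frac1{\sqrt n}\Big)(\cK+1)\Big]+C\mathsf B .
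\end{equation}
Lemma~\ref{lem:static}, \eqref{eq:blockinfo} and the bound $\log L\le3\eps n$ give $\mathsf B\le C(\cR_{h-1}^2/n+\eps\cK+1)$.

If $Nm^3\cR_{h-1}/n$ is below a small constant, the multiples of $\cK$ on the right can be absorbed. With $B=\kappa N^6$, we then have
\begin{equation}\label{eq:rec}
\cR_{m+1}\le B\sum_{j=0}^h(j+1)^2\rho_j(\cR_{m-j-1}-\cR_{m+1})+B\big(m^6\cR_{h-1}^2/n+1\big).
\end{equation}

\emph{Step 4: solving the recursion.} Let $\gamma=c/(Bm_1^4)$ with $c$ small, and $E(l)=\sqrt\eps\,e^{-\gamma l}(1+\gamma l)^{-6}$. We show by induction that $\cR_l\le nE(l)+2B$ for $l\ge m_1$. For $l\le4m_1+4$ this follows from $\cR_l\le3\eps n$.

Suppose that it first fails at $m+1$. Then $Nm^3\cR_{h-1}/n\le CN\sqrt\eps\gamma^{-3}+o(1)$, so \eqref{eq:rec} applies. Moreover $D_j\le n(E(m-j-1)-E(m+1))$. We bound the right side of \eqref{eq:rec} in three parts.
\begin{itemize}
\item The terms $j\le m_1$ total at most $CBm_1^4\gamma\,nE(m+1)\le nE(m+1)/2$.
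\item For $m_1<j\le h$ we have $E(m-j-1)\le Ce^{\gamma j}E(m+1)$. These terms total at most $CB\sqrt\eps\gamma^{-3}(nE(m+1)+B)$.
\item The last term is at most $CB\sqrt\eps\gamma^{-6}nE(m+1)+B+o(1)$.
\end{itemize}
For large $A_0$ the sum is at most $nE(m+1)+2B$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
\emph{A moment slightly above one.} By Proposition~\ref{prop:start}, we can choose a large but bounded $t_0$ with $\cM(t_0)\le\eps n/50$, where $N=t_0^2$ and $\eps=N^{-A_0}$. A clock exceeds the cap with probability at most $e^{-N}$, so $L_1\le\exp(2e^{-N}n)K_{t_0}$. Since $t_0$ is large, $e^{-N}$ is much smaller than the rate $e^{-C(1+t_0)}(\eps/50)^4$ in Lemma~\ref{lem:tail}. Hence the event $\log L_1>\eps n/4$ is exponentially unlikely under $L_1\QQ$.

As $L_1\le e^{Cn}$, there is a small constant $\delta_0>0$ with $\E_\QQ L_1^{1+2\delta_0}\le e^{\delta_0\eps n}$. Proposition~\ref{prop:boot} with $q=m_1=1$ gives
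\begin{equation}\label{eq:phase1}
\delta_0^{-1}\log\E_\QQ L_l^{1+\delta_0}\le ne^{-\gamma l}+C\qquad(1\le l\le\log^2n).
\end{equation}

\emph{A truncated fourth moment.} Now take $\delta=\delta_0/2$, $q=4$ and $\eps=3e^{-\gamma m_1}$, with $m_1$ a large constant. By \eqref{eq:phase1}, Proposition~\ref{prop:boot} applies again. With $M=e^{cn}$ it gives
\begin{equation}\label{eq:phase2}
\E_\QQ[L_l\min(L_l,M)^3]\le C\qquad(C\log n\le l\le\log^2n).
\end{equation}

\emph{Convergence to one.} Keep these parameters but set $q=1$. Let $m\ge m_2=\lceil C\log n\rceil$, so that $\cR_{h-1}\le C$. We improve the bound on $\mathsf B$ in \eqref{eq:master}.

The law $\nu$ of $V$ given $W$ has a density $f$ with respect to $\mu$, equal to the product of the kernels of the two halves divided by $L$. By \eqref{eq:phase1}, all three kernels have bounded $(1+\delta_0)$-th moments. In particular, $\Pi$ has bounded $L^2$ density with respect to the true law $L\QQ'$ of $W$. So by Markov's inequality, for each $\eta>0$ the mass $r=\nu(f>n^\eta)$ satisfies $\E_\Pi r\le Cn^{-c\eta}$. Also, $D=\KL(\nu\|\mu)\le C\log^2n$ outside a negligible event.

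Split $\nu$ according to whether $f\le n^\eta$. Use Cauchy--Schwarz on the first part and Lemma~\ref{lem:static} on the second. This gives
\[|\E_\nu b|\le n^{\eta/2}\|\Cov_\mu(a)\|_\op^{1/2}+Cr+C(D+1)/\sqrt n .\]
Take $\eta$ small and apply Lemma~\ref{lem:replica}(2). On the exceptional event of that lemma, use the bound $|\E_\nu b|\le C$ from Lemma~\ref{lem:static}. We get $\mathsf B\le n^{-c}$. Now \eqref{eq:K}, \eqref{eq:master} and \eqref{eq:phase1} give
\[\cR_{m+1}\le C\sum_{j=0}^he^{-\gamma j/2}(\cR_{m-j-1}-\cR_{m+1})+n^{-c}.\]
Arguing at the first failure as in Step 4, we obtain $\cR_m\le Ce^{-\gamma'(m-m_2)}+n^{-c}$ for a small $\gamma'>0$. By Pinsker's inequality, $\E_\QQ|L_m-1|\le n^{-c}$ for some even $m=O(\log n)$.

Finally, let $L'=\min(L_m,M)-1$ and $L''=(L_m-M)_+$. Apply Markov's inequality over $J$ to the last estimate and to \eqref{eq:phase2}, losing a sufficiently small power of $n$. The bounds in the theorem follow from $\|L'\|_3^3\le\|L'\|_1^{1/3}\|L'\|_4^{8/3}$ and $L''\le M^{-3}L_m\min(L_m,M)^3$.
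\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pf}

Fix a disorder satisfying Theorem~\ref{thm:kernel}. Norms are now with respect to $\mu$.

\emph{Poincar\'e inequality.} Let $f$ have mean zero. For a sequence of updates $i_1,\dots,i_k$, put $f_0=f$ and $f_j=E_{i_j}f_{j-1}$. Then
\[
\ip f{f-f_k}=\sum_j\ip{f-E_{i_j}f}{f_{j-1}-f_j}\le\Big(\sum_j\|f-E_{i_j}f\|_2^2\Big)^{1/2}\big(\|f\|_2^2-\|f_k\|_2^2\big)^{1/2}.
\]
Also $\|f\|_2^2-\|f_k\|_2^2\le2\ip f{f-f_k}$. Averaging over the clocks gives $\ip f{f-Qf}\le2N\cE(f)$. This is the union bound for projections \cite{Gao}.

Theorem~\ref{thm:kernel} gives $\ip f{Q^mf}\le n^{-c}\|f\|_2^2+e^{-cn}\|f\|_\infty^2$. If the second term is the larger, then $\|f\|_2^2\le n^ce^{-cn}\|f\|_\infty^2$ and (1) holds. Otherwise, Jensen's inequality for the spectral measure gives
\[\ip f{Qf}\le(2n^{-c})^{1/m}\|f\|_2^2\le(1-c')\|f\|_2^2,\]
and (1) follows again.

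\emph{Approximate tensorization.} By homogeneity and continuity, assume that $f>0$ and that $\nu=f\mu$ is a probability measure. Let $g=f^{2/3}$ and $\bar g=g-\E_\mu g$. The convexity inequality of Ricard and Xu \cite{RX} states that $(\E g)^2+(p-1)\|\bar g\|_p^2\le\|g\|_p^2$ for $1<p\le2$. With $p=3/2$ and H\"older's inequality,
\[
\ip g{Q^mg}\le(\E_\mu g)^2+n^{-c}\|\bar g\|_{3/2}^2+e^{-cn}\|g\|_\infty^2\le1+e^{-cn}\|f\|_\infty^{4/3}.
\]
Run the stationary heat-bath dynamics of $\nu$, using the clocks of $m$ blocks. Its path law has relative entropy at most $\Ent f+mN\sum_i\E_\mu\Ent_if$ with respect to the corresponding law for $\mu$. Both of its endpoints $x,y$ have law $\nu$. The entropy inequality, applied to $\log g(x)+\log g(y)$, gives
\[\tfrac43\Ent f\le\Ent f+mN\sum_i\E_\mu\Ent_if+\log\big(1+e^{-cn}\|f\|_\infty^{4/3}\big).\]
Since $\log(1+s)\le Cs^{3/4}$, this proves (2).

\emph{Mixing.} Let $c$ be the constant in (2). We have $\frac d{dt}\Ent P_tf\le-\sum_i\E_\mu\Ent_iP_tf$ and $\|P_tf\|_\infty\le\|f\|_\infty$. So for a density $f\le e^{cn/2}$,
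\[\Ent P_tf\le cn\,e^{-t/(C\log n)}+e^{-cn/2}.\]
Pinsker's inequality gives the claim for warm starts.

By Proposition~\ref{prop:start}, there is a bounded $t_1$ with $\cM(t_1)\le cn/40$. Apply Lemma~\ref{lem:tail} and Markov's inequality. With probability at least $1-e^{-c'n}$, for all $x$ outside a set of mass $e^{-c'n}$, the law $P_{t_1}(x,\cdot)$ is within $e^{-c'n}$ in total variation of a law with density at most $e^{cn/2}$. This proves (3) after decreasing $c$. \qed

\section{Applications}\label{sec:app}

\subsection{Spectral Independence}

As in \cite{AJKPV}, we test the Poincar\'e inequality on linear functions. We state the result in covariance form, for the unpinned measure.

\begin{corollary}
If $\beta<\beta_d$, then $\|\Cov_\mu(\sigma)\|_\op\le C$ with probability at least $1-n^{-c}$.
\end{corollary}

\begin{proof}
For $|\theta|=1$, the function $f=\ip\theta\sigma$ has $\cE(f)\le1$ and $\|f\|_\infty^2\le n$. Apply Theorem~\ref{thm:main}(1).
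\end{proof}

\subsection{Sampling in Nearly Linear Time}

\begin{corollary}
For $\beta<\beta_d$ there are constants $k,C,c$ such that the following holds with probability at least $1-n^{-c}$, for all $\eps\in[e^{-cn},1]$. Start from a uniform configuration. Run Glauber dynamics at inverse temperatures $\beta/k,2\beta/k,\dots,\beta$, for time $C\log n\log(n/\eps)$ at each. Then the output is within $\eps$ of $\mu$ in total variation.
\end{corollary}

\begin{proof}
On $\cC$, the density of one Gibbs measure in this sequence with respect to the next is at most $e^{Cn/k}$. Choose $k$ so that this is a warm start for Theorem~\ref{thm:main}(3), and apply that theorem at each temperature with error $\eps/k$. Markov kernels contract total variation, so the errors add.
\end{proof}

Each update reads $O(n^{p_*-1})$ couplings. For inverse-polynomial $\eps$, the expected cost is therefore $O(n^{p_*}\log^2n)$ arithmetic operations, on an input of $\Theta(n^{p_*})$ couplings when $\xi_{p_*}>0$.

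\appendix
\section{Deferred Proof of Lemma~\ref{lem:replica}}\label{app}

In this appendix $J$ is not conditioned on $\cC$. For fixed $k$, let $\mathbb S_k$ be the law under which $\sigma^{(1)},\dots,\sigma^{(k)}$ are independent and uniform, and $J=g+\sum_la(\sigma^{(l)})$ with $g$ standard Gaussian. The law of $J$ and $k$ Gibbs samples has density $e^\Xi\bar Z^{-k}$ with respect to $\mathbb S_k$.

\begin{lemma}\label{lem:spike}
Fix $k$ and $\eps>0$. There is $c>0$ such that, with $\mathbb S_k$-probability at least $1-e^{-cn}$, the masses $\mu^{\otimes2}(|R|>\eps)$ and $\mu(|R(\cdot,\sigma^{(l)})|>\eps)$, $l\le k$, are all at most $e^{-cn}$.
\end{lemma}

\begin{proof}
By symmetry take $l=1$, and gauge $\sigma^{(1)}$ to be all ones. Let $A$ be the event that both masses are at most $e^{-c_\eps n/2}$. For Gibbs samples, Lemma~\ref{lem:rs} shows that $A$ holds and $e^\Xi\bar Z^{-k}\le e^{o(n)}$ with probability $1-o(1)$. Hence $\mathbb S_k(A)\ge e^{-o(n)}$.

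By concentration for products of Gaussian and Bernoulli measures, $(g,\sigma^{(2)},\dots,\sigma^{(k)})$ is within Euclidean distance $\eta\sqrt n$ of $A$ except with exponentially small probability. Such a displacement moves $J$ by at most $C_k\eta\sqrt n$, and changes both masses by a factor of at most $e^{C_k\eta n}$. Take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:replica}(1)]
Write $\E_{x,y}$ for expectation under $\mathbb S_2$ given the two configurations. Then
\[\QQ(x,y)=4^{-n}e^{\ip{a(x)}{a(y)}}\,\E_{x,y}[1_\cC\bar Z^{-2}]/\PP(\cC).\]
The function $w\mapsto\E\bar Z(g+w)^{-k}$ is log-concave by Pr\'ekopa's theorem, and it is gauge invariant. Every gauge orbit averages to $0$, so this function is largest at $w=0$. By Lemma~\ref{lem:rs}, $\E_{x,y}\bar Z^{-k}\le C$ for $k=2,4$.

For the lower bound, each possible overlap in $[-\eps_1,\eps_1]$ has $\mathbb S_2$-probability at least $e^{-2\eps_1^2n}$. So for small $\eps_1$, Lemma~\ref{lem:spike} with $\eps=\eps_0$ remains valid given $x,y$. The event $J\in\cC$ also has conditional probability $1-o(1)$, provided the constant defining $\cC$ is large, since the shift adds $O(1)$ to the Hessian. On these events,
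\[\bar Z\le2\bar Z\,\mu\big(|R(\cdot,x)|\le\eps_0,\ |R(\cdot,y)|\le\eps_0\big).\]
The right side has bounded $\E_{x,y}$-expectation, by the determinant estimate used for \eqref{eq:rep}. Hence $\E_{x,y}[1_\cC\bar Z^{-2}]\ge c$, and \eqref{eq:feat} gives the first claim.

These bounds also show that $\QQ(dJ\mid x,y)$ has bounded $L^2$ density with respect to $\mathbb S_2(dJ\mid x,y)$. Under the latter law, $h_i(x)$ is Gaussian with bounded mean and variance. So $|h_i(x)|\le C$ with conditional $\QQ$-probability at least $1/2$, which gives the second claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:replica}(2)]
Take six samples and put $\Delta_j=a(\sigma^{(2j-1)})-a(\sigma^{(2j)})$. Then
\[\mathcal T:=\operatorname{tr}\Cov_\mu(a)^3=\mu^{\otimes6}(F),\qquad F=\tfrac18\ip{\Delta_1}{\Delta_2}\ip{\Delta_2}{\Delta_3}\ip{\Delta_3}{\Delta_1}.\]
Let $\mathcal T'=\mu^{\otimes6}(F1_{S\le3\eps_0^2})$. By \eqref{eq:rep}, $\E[\bar Z^6\mathcal T']=\E_{\rm unif}[e^\Xi F;\,S\le3\eps_0^2]$.

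Under the uniform law, the vector $Y=(\sqrt nR_{ll'})_{l<l'}$ is a normalized sum of i.i.d.\ bounded vectors with identity covariance. Newton's identities give
\[\ip{a(\sigma^{(l)})}{a(\sigma^{(l')})}=\tfrac12\zeta''(0)(Y_{ll'}^2-1)+O\big(n^{-1/2}(1+|Y_{ll'}|)^{p_*}\big).\]
Fix a small $\eta>0$. By \eqref{eq:rep}, the region $|Y|^2>\eta\log n$ contributes a polynomially small amount. On its complement, the multivariate Berry--Esseen theorem replaces $Y$ by a standard Gaussian vector, again with polynomially small error.

The resulting Gaussian integral vanishes. Indeed, the weight $e^\Xi$ becomes a product of identical factors, one for each $Y_{ll'}$, and is integrable because $\zeta''(0)<1$. Under this weight, $\ip{\Delta_1}{\Delta_2}$ has mean zero and involves different coordinates from the other two factors. Thus $|\E\bar Z^6\mathcal T'|\le n^{-c}$.

Let $A=\{J:\mu^{\otimes2}(|R|>\eps_0/3)\le e^{-cn}\}$ with $c$ small. On $A$ we have $|\mathcal T-\mathcal T'|\le e^{-c'n}\mu^{\otimes6}(S\le3\eps_0^2)$, so \eqref{eq:rep} makes $\E[\bar Z^6|\mathcal T-\mathcal T'|;A]$ exponentially small. Also
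\[\E[\bar Z^6|\mathcal T'|;A^c]\le Cn^3\,\E_{\mathbb S_6}[e^\Xi;\,S\le3\eps_0^2,\ A^c],\]
which is exponentially small by H\"older's inequality, \eqref{eq:rep} and Lemma~\ref{lem:spike}. Hence $\E[\bar Z^6\mathcal T;A]\le2n^{-c}$. Since $\mathcal T\ge\|\Cov_\mu(a)\|_\op^3\ge0$, Markov's inequality and Lemma~\ref{lem:rs} finish the proof.
\end{proof}

\end{document}
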